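# Proof of the Hamel–Rossi conjecture on asymptotic one-dimensional symmetry

Claude

*Autonomous unpublished manuscript*

**Abstract.** Hamel and Rossi conjectured that invading solutions of $u_t=\Delta u+f(u)$ become locally planar when the initial support is convex, or satisfies a weaker opening condition. They proved this for Fisher–KPP reactions. We prove it in every dimension for every $C^1$ reaction with the invasion property, with no nondegeneracy assumption. We also determine all limit profiles, which they had left open even in the Fisher–KPP case.

## 1. Introduction

Let $u$ solve
$$u_t=\Delta u+f(u)\quad\text{in }(0,\infty)\times\mathbb R^N,\qquad u(0,\cdot)=\mathbf 1_U,\tag{1.1}$$
where $f\in C^1([0,1])$, $f(0)=f(1)=0$, and $U\neq\emptyset$ is measurable. We always assume:

- **Invasion.** There are $\theta\in(0,1)$ and $\rho>0$ such that the solution with datum $\theta\mathbf 1_{B_\rho}$ tends to $1$ locally uniformly.
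- **Thickness.** Every point of $U$ is within a fixed distance of a ball of radius $\rho$ contained in $U$.

By results of Du and Poláčik (see [HR3, §2.1]), invasion is equivalent to
$$f>0\text{ on a left neighbourhood of }1,\qquad \int_s^1f>0\ \text{ for all }s\in[0,1).\tag{1.2}$$

Let $d(x)=\operatorname{dist}(x,U)$, and let $\pi_x$ be the set of points of $\overline U$ nearest to $x$. Let $\Omega(u)$ be the set of locally uniform limits of $u(t_k,x_k+\cdot)$, with $t_k\to\infty$ and $x_k$ arbitrary. The *opening condition* is
$$\limsup_{d(x)\to\infty}\ \sup_{\xi\in\pi_x,\ y\in U\setminus\{\xi\}}\ \frac{x-\xi}{|x-\xi|}\cdot\frac{y-\xi}{|y-\xi|}\le0.\tag{1.3}$$
It holds for every set at finite Hausdorff distance from a convex set [HR1].

**Conjecture** (Hamel–Rossi [HR1, last section]). *Under (1.3), every element of $\Omega(u)$ is one-dimensional, and is either constant or strictly monotone.*

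### Previous results

For bounded $U$, one-dimensional symmetry follows from the reflection argument of Jones [J]. Du and Matano [DM] describe the profiles arising from localized data for multistable reactions, under nondegeneracy assumptions. Data close to a half-space are treated, for various classes of $f$, in [BH, MN, P1].

For general $U$, the best result is [HR1]. It proves the conjecture when $f>0$ on $(0,1)$ and $f(s)/s$ is nonincreasing. Its proof uses the subadditivity of $f$, and it leaves open whether the limits are travelling fronts.

For other reactions admitting a front, [HR2] locates the level sets up to $o(t)$. For weakly bistable reactions, also in periodic media, [GHR] finds fronts along *some* sequences $(t_k,x_k)$. Entire solutions are classified in [GWZ] for concave $C^2$ reactions. To my knowledge, the conjecture was open even for the cubic bistable reaction and convex $U\subset\mathbb R^2$.

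### New results

Under (1.2) there need not be a front from $1$ to $0$. Section 2 constructs instead the *minimal terrace* (cf. [DGM, P2]). It consists of *platforms* $1=a_0>\dots>a_m=0$, speeds $0<c_1\le\dots\le c_m$, and strictly decreasing profiles satisfying
$$\phi_j''+c_j\phi_j'+f(\phi_j)=0,\qquad\phi_j(-\infty)=a_{j-1},\quad\phi_j(+\infty)=a_j.$$
If a front from $1$ to $0$ exists, as in the monostable, ignition and bistable cases, then $m=1$ and $\phi_1$ is the front of minimal speed.

Say that a sequence $x_k$ with $d(x_k)\to\infty$ *has direction $n$* if
$$y_k\in U,\quad \frac{|x_k-y_k|}{d(x_k)}\to1\qquad\Longrightarrow\qquad\frac{x_k-y_k}{|x_k-y_k|}\to n.$$
The first theorem does not assume (1.3).

**Theorem 1.** *Let $t_k\to\infty$ and let $x_k$ have direction $n$. Every subsequential limit of $u(t_k+t,x_k+x)$ is either a platform $a_j$ or a wave $\phi_j(x\cdot n-c_jt+z)$ with $z\in\mathbb R$.*

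Let $\mathcal E$ be the set of limits of $(x_k-\xi_k)/|x_k-\xi_k|$ with $d(x_k)\to\infty$ and $\xi_k\in\pi_{x_k}$.

**Theorem 2.** *The conjecture is true. More precisely, if (1.3) holds and $d$ is unbounded, then*
$$\Omega(u)=\{a_0,\dots,a_m\}\cup\{\phi_j(x\cdot e+z):\ 1\le j\le m,\ e\in\mathcal E,\ z\in\mathbb R\}.$$

If $d$ is bounded, then simply $u\to1$ uniformly. Examples in [HR1] show that neither thickness nor (1.3) can be dropped.

### Method

The starting point is the idea of Alfaro and Hilhorst [AH] of changing the speed of the wave. The resulting profiles no longer connect equilibria, but once truncated and composed with a distance function they are barriers. Here such profiles locate the fronts. They also give a sharp gradient bound and, through a sliding argument, the inequality $w_t\ge c|\nabla w|$ for limits $w$.

The main new step is Proposition 8. It shows that the part of the solution resembling a front with the wrong normal travels strictly more slowly than the front itself.

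We also use the time-shift correction of Fife and McLeod [FM], the sliding method of Berestycki and Nirenberg (for cone monotonicity, cf. [W]), Modica's idea of bounding $|\nabla u|$ by a function of $u$, and Agmon–Davies weighted estimates.

### Conventions

We write $X=(t,x)$, set $c_0=0$, and extend $f$ to a $C^1$ function on $\mathbb R$. The first derivatives of $u$ are strong solutions of $L(\cdot)=0$, where $L=\partial_t-\Delta-f'(u)$. Limits of translates are taken along subsequences, in $C^1_{\rm loc}$.

We use two smoothings.

- $\tilde d$ is a mollification of $d$, with $\tilde d-d$ bounded and $|\nabla\tilde d|\le1$.
- $\omega$ is a smooth convex function with $|y|\le\omega(y)\le\max(|y|,r_0)$ and $|\nabla\omega|\le1$.

By smoothing at a large scale, $|\Delta\tilde d|$ and $\Delta\omega$ can be made as small as we wish.

## 2. The terrace and waves with perturbed speed

Through $\phi'=-P(\phi)$, decreasing waves of speed $c$ correspond to positive solutions of
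$$PP'=cP-f.\tag{2.1}$$
If $f(a)=0$, let $\lambda_-(c,a)\le\lambda_+(c,a)$ be the roots of $\lambda^2-c\lambda+f'(a)=0$, when they are real. We use two facts, valid for $c>0$.

**(F1)** If $P>0$ solves (2.1) to the right of $a$ and $P(a+)=0$, then the roots are real and $P(s)/(s-a)$ tends to a nonnegative root. If $c^2>4f'(a)$, exactly one such solution has limit $\lambda_+$. We call it *steep*. This is standard phase-plane analysis (cf. [AW, §4]).

**(F2)** If $P(s_0)>0$ and $f(s)\le c^2(s-s_0)/4$ on $[s_0,s_1]$, then $P(s)\ge P(s_0)+c(s-s_0)/2$ there. Indeed $P'=c-f/P\ge c/2$ as long as $P\ge c(s-s_0)/2$.

**Construction of the terrace.** Let $E_{c,b}$ solve $E'=c\sqrt{2E^+}-f$ on $[0,b]$ with $E(b)=0$. The right side is nondecreasing in $E$. Hence $E_{c,b}$ is unique, continuous in $(c,b)$, and nonincreasing in $c$.

Call a zero $b>0$ of $f$ *admissible* if $f>0$ on a left neighbourhood of $b$ and $E_{0,b}>0$ on $[0,b)$. By (1.2), $1$ is admissible. For admissible $b$, the set of $c\geq0$ with $E_{c,b}>0$ on $[0,b)$ is an interval $[0,c(b))$. It is bounded by (F2).

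Fix $\eta>0$ such that $f'$ oscillates by less than $c(1)^2/8$ on intervals of length $\eta$. Let $b$ be admissible with $c:=c(b)\ge c(1)$. Then $E_{c,b}\ge0$, and $P=\sqrt{2E_{c,b}}$ has a zero in $[0,b)$.

At a zero $a\in(0,b)$ of $P$ we have $f(a)=0$ and $\int_s^af\ge0$ for $s<a$, so $f'(a)\le0$. Apply (F2) to $\sqrt{2E_{c',b}}$ and let $c'\uparrow c$. This gives
$$P(s)\ge c(s-a)/2\quad\text{on }[a,\min(a+\eta,b)].$$
Thus the positive zeros of $P$ are $\eta$-separated. Also $f>0$ on a left neighbourhood of $a$: if $f(s_0)\le0$ with $s_0<a$ close to $a$, then (F2) would give $P(a)>0$.

If the smallest zero $a$ of $P$ is positive, it is admissible and $c(a)>c$. We then repeat the construction from $a$. Starting from $b=1$, we reach $0$ in finitely many steps.

The result is a function $P_*$ on $[0,1]$ whose zeros are the $a_j$ and whose arcs define the $\phi_j$. We have $f'(a_j)\le0$ for $j<m$, and $f'(0)\le c_m^2/4$ by (F1). If the last inequality is strict, (F2) gives $P_*(s)\ge c_ms/2$ near $0$ as above. So in all cases
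$$P_*(s)/(s-a_j)\to\lambda_+(c_j,a_j)\quad\text{as }s\downarrow a_j.$$
If a decreasing front from $1$ to $0$ has speed $c$, then $c\ge c_1$ and $E_{c_1,1}\ge E_{c,1}>0$ on $(0,1)$, so $m=1$.

**Faster waves.** Equation (2.1) gives the following comparison.

**(F3)** If a solution $Q$ with speed $c'\ge c_j$ exceeds $P_*$ at some $s_0>a_j$, then $Q^2-P_*^2$ increases on $[s_0,1]$. In particular $Q$ does not vanish on $[s_0,1]$.

For $c'>c_j$ this applies to the steep solution $Q$ issued from $a_j$. It yields a *fast wave* $\Psi$ of speed $c'$ on $[0,\infty)$, with $\Psi(0)=1$, $0<\Psi-a_j\le Ce^{-c_jz/2}$, and $\Psi''>0$ for large $z$. We set $\Psi=1$ for $z<0$.

**Slower waves.** Let $c_{j-1}<c_j$ and $0<c'<c_j$. For $b'<a_{j-1}$ close to $a_{j-1}$, we have $f>0$ on $[b',a_{j-1})$, and $E_{c',b'}>0$ on $[0,b')$ by continuity. This yields a *slow wave* $\Phi$ of speed $c'$ on a bounded interval $[0,l]$, with $\Phi(0)=b'$, $\Phi'(0)=0$ and $\Phi(l)=0$. Extend it by constants. If $0<\sigma<c'$ and $(N-1)/R_0\le c'-\sigma$, then
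$$\Phi(|x-y|-R_0-\sigma t)\tag{2.2}$$
is a subsolution for every $y$.

## 3. Spreading and a gradient bound

**Lemma 3.** *Let $1\le j\le m$.*

*(a) If $0<\sigma<c_j$, then $\liminf_{t\to\infty}\inf_{d(x)\le\sigma t}u(t,x)\ge a_{j-1}$.*

*(b) If $\sigma>c_j$, then $u(t,x)\le a_j+Ce^{-c_j(d(x)-\sigma t)/2}$.*

*Proof.* (a) We may assume $c_{j-1}<c_j$. Invasion and thickness give $T$ with $u(T,\cdot)\ge\Phi(d-R_0)$. Compare with (2.2) for all $y\in U$. The claim follows because $\sigma<c_j$ is arbitrary and $b'$ is arbitrarily close to $a_{j-1}$.

(b) Take a fast wave of speed $c'\in(c_j,\sigma)$, and $\omega$ with $\Delta\omega\le\sigma-c'$. Put $\bar u(t,y)=\Psi(d(x)-\omega(y-x)-\sigma t)$. Then $\bar u(0,\cdot)=1$ on $U$, and where $\bar u<1$,
$$\bar u_t-\Delta\bar u-f(\bar u)=|\Psi'|(\sigma-c'-\Delta\omega)+\Psi''(1-|\nabla\omega|^2).$$
This is nonnegative as long as $d(x)-r_0-\sigma t$ exceeds a fixed constant. Comparison gives (b) in that range. Outside it, (b) is trivial. ∎

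**Lemma 4.** *(a) For each $K>0$, $|u_t|+|\nabla u|\le C_K(u+e^{-Kt})$ for $t\ge2$.*

*(b) If $t_k\to\infty$, $u(X_k)\to0$ and $\log u(X_k)=o(t_k)$, then $\limsup|\nabla\log u(X_k)|\le\lambda_+(c_m,0)$.*

*Proof.* Let $c>c_m$ and let $Q$ be the steep solution from $0$ with speed $c$. Choose $\gamma\in(0,1/4]$ and $\eta\in(0,1]$ with $f(s)\le(1-2\gamma)c^2s/4$ on $[0,\eta]$. For $\varepsilon>0$ solve
$$P'=c+\mu-\frac fP,\qquad P(0)=\frac{c\varepsilon}2,\qquad\mu(s)=c\Big(\frac{\varepsilon}{s+\varepsilon}\Big)^{\gamma}.$$
Since $P^2-Q^2$ increases, $P\ge\lambda_0(s+\varepsilon)$ on $[0,1]$, with $\lambda_0>0$ independent of $\varepsilon$. As in (F2), $P\ge c(s+\varepsilon)/2$ on $[0,\eta]$. Hence $f/P^2\le(1-2\gamma)/(s+\varepsilon)+C_0$ on $[0,1]$.

The function $D=\varepsilon\,\partial_\varepsilon P$ solves
$$D'=\frac{\gamma\mu s}{s+\varepsilon}+\frac f{P^2}D,\qquad D(0)=\frac{c\varepsilon}2.$$
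Comparison gives $0<D\le e^{C_0s}(s+\varepsilon)\mu$. With $K_0=\gamma\lambda_0^2e^{-C_0}$ it follows that
$$P^2P''-fP'+f'P=P^2\mu'\le-K_0D.$$

Now let $\varepsilon=Ae^{-K_0t}$, so that $P_t=-K_0D$. Then $L[P(t,u)]\ge P''(P^2-|\nabla u|^2)$. Since $L|\nabla u|\le0$ weakly,
$$L(|\nabla u|-P)\le P''\,(|\nabla u|+P)\,(|\nabla u|-P).$$
The coefficient is bounded on compact time intervals in $[1,\infty)$. For large $A$ we have $|\nabla u|\le P$ at $t=1$, and therefore for all $t\ge1$.

As $\varepsilon\downarrow0$, $P'$ stays bounded and $P$ decreases to a solution of (2.1) that lies above $Q$ and vanishes at $0$. By (F1) this limit is $Q$. Integrating the bound on $D/\varepsilon$ in $\varepsilon$, we get
$$|\nabla u|\le Q(u)+C\varepsilon^\gamma(u+\varepsilon)^{1-\gamma},\qquad\varepsilon=Ae^{-K_0t}.$$
This gives (b) on letting $c\downarrow c_m$.

For large $c$ we can take $\gamma=1/4$, $\eta=1$, $C_0=0$ and $\lambda_0=c/2$, so that $K_0=c^2/16$ is arbitrarily large. This gives the gradient bound in (a). Finally, $y=u+e^{-Kt}$ satisfies $|\nabla y|+|y_t-\Delta y|\le Cy$. Comparison with the heat flow shows that its values on any unit cylinder are comparable. Interior estimates for $u$ then bound $u_t$. ∎

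In particular, suppose $t_k\to\infty$ and $e^{-Kt_k}\le u(X_k)\to0$. Then $u(X_k+\cdot)/u(X_k)$ subconverges in $C^1_{\rm loc}$ to a positive entire solution of
$$h_t=\Delta h+f'(0)h.\tag{3.1}$$

## 4. Monotonicity of the limits

Fix a terrace speed $c$. Let $i$ be the smallest index with $c_i=c$, put $b=a_{i-1}$, and fix $c_{i-1}<\sigma_1<\sigma_0<c$.

Let $\mathcal H$ be the set of limits of $u(X_k+\cdot)$ with $t_k\to\infty$ and $\liminf d(x_k)/t_k\ge\sigma_0$. It is a compact, translation-invariant set of entire solutions with values in $[0,b]$. By Lemma 4, the functions $\log w$ with $w\in\mathcal H\setminus\{0\}$ are uniformly Lipschitz.

For $\sigma\in(\sigma_0,c)$, let $v$ be the solution with datum $\Phi(d-R_0)$, where $\Phi$ is as in (2.2) with $a_i<b'<b$. Comparison with (2.2) gives $v(t,x)\ge v(0,x+y)$ for $|y|\le\sigma t$. Hence
$$v_t\ge\sigma|\nabla v|.\tag{4.1}$$
Also $b'\le v\le b$ on $\{d\le\sigma t\}$, and the only entire solution with values in $[b',b]$ is $b$. So $v\to b$ and $v_t\to0$ uniformly on $\{d\le\sigma_0t\}$.

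**Lemma 5.** *There is $T$ such that*
$$v(t-T,x)\le u(t,x)\le v(t+T,x)+o(1)\quad\text{as }t\to\infty,\tag{4.2}$$
*uniformly on $\{d\ge\sigma't\}$ for each $\sigma'>\sigma_1$. Every constant $\beta>0$ in $\mathcal H$ satisfies $f'(\beta)\le0$.*

*Proof.* First we show that if $v(X_k+\cdot)\to\beta>0$ with $t_k\to\infty$, then $f'(\beta)\le0$. Suppose instead that $f'(\beta)>0$. Then $\beta<b$, so $d(x_k)\to\infty$. Choose $\beta'\in(0,\beta)$ with $f<0$ on $[\beta',\beta)$, and $s_k<t_k$ with $v(s_k,x_k)=\beta'$. Then $s_k\to\infty$ and $t_k-s_k\to\infty$.

By (4.1), a limit $w$ of $v(s_k+\cdot,x_k+\cdot)$ satisfies $w\le\beta$ and increases to a constant zero of $f$, necessarily $\beta$. Thus $\beta-w>0$ tends to $0$ while solving a linear equation whose potential tends to $f'(\beta)>0$ locally uniformly. Comparison with the principal Dirichlet eigenfunction of a large ball rules this out.

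Consequently, for $\delta=\sigma_1^2/24$ there is $M$ with
$$f(v)-vf'(v)+Mv_t\ge-\delta v\quad\text{for }t\ge M.\tag{4.3}$$
This is clear for small $v$. A sequence of counterexamples would have $v_t\to0$. By the strong maximum principle and (4.1), it would produce a constant limit $\beta>0$ with $f'(\beta)\ge\delta$.

The lower bound in (4.2) follows from invasion and thickness. For the upper bound, take $|\Delta\tilde d|\le\sigma_1/4$. On the domain $\{\tilde d>\sigma_1t+R\}$ put
$$\chi=\eta\,e^{-\sigma_1(\tilde d-\sigma_1t-R)/4},\qquad\bar u=(1+\chi)\,v(t+\tau(t),x),$$
where $\tau\ge M$ and $\tau'\ge0$. Then $\chi_t-\Delta\chi\ge3\delta\chi$. For small $\eta$,
$$(1+\chi)f(v)-f((1+\chi)v)\ge\chi\,(f(v)-vf'(v)-\delta v).$$
With (4.1) and (4.3) this yields
$$\bar u_t-\Delta\bar u-f(\bar u)\ge(\tau'-C\chi)v_t+\delta\chi v.$$

By Lemma 3(b), choose $R$ so that $u\le b(1+\eta/3)$ in the domain and $u$ vanishes there at $t=0$. Choose $\tau'=Ce^{-\sigma_1(\sigma_0-\sigma_1)t/4}$. The right side above is then nonnegative where $\tilde d\ge\sigma_0t+R$.

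In the rest of the domain, $v$ is uniformly close to $b$ and $v_t$ is uniformly small if $\tau(0)$ is large. So the right side is nonnegative there too, and $\bar u\ge u$ on the lateral boundary. Thus $u\le\bar u$. Since $\tau$ is bounded, (4.2) follows.

Finally, if translates of $u$ tend to a constant $\beta\in\mathcal H$, then by (4.2) so do the same translates of $v$. The first step applies. ∎

**Lemma 6.** *Every $w\in\mathcal H$ satisfies $w_t\ge c|\nabla w|$. Either $w$ is constant or $w_t>0$ everywhere.*

*Proof.* Let $|e|<c$ and choose $\sigma>|e|$. By (4.1) and (4.2), every $w\in\mathcal H$ satisfies
$$w(t+s,x+y)\ge w(t,x)\quad\text{for }s\ge2T+|y|/\sigma.\tag{4.4}$$
Write $w^s=w(\cdot+s,\cdot+se)$. Let $s_*\geq0$ be least such that $w^s\ge w$ for all $s\ge s_*$ and all $w\in\mathcal H$. Suppose $s_*>0$. Then there are $s_k\uparrow s_*$ with
$$1+\varepsilon_k:=\sup_{w\in\mathcal H\setminus\{0\}}\frac{w(0)}{w^{s_k}(0)}>1.$$
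The Lipschitz bound on $\log w$ gives $\varepsilon_k\to0$. Choose $w_k$ so close to the supremum that the nonnegative functions
$$g_k=\frac{(1+\varepsilon_k)w_k^{s_k}-w_k}{\varepsilon_kw_k(0)}$$
satisfy $g_k(0)\to0$.

A limit $w$ of $w_k$ satisfies $w^{s_*}\ge w$ with equality at the origin. So $w^{s_*}\equiv w$, and (4.4) forces $w$ to be a constant $\beta$. Moreover,
$$(\partial_t-\Delta+C)g_k\ge\frac{(1+\varepsilon_k)f(w_k^{s_k})-f((1+\varepsilon_k)w_k^{s_k})}{\varepsilon_kw_k(0)}.$$
The right side tends locally uniformly to $0$ if $\beta=0$, and to $-f'(\beta)\ge0$ otherwise. Duhamel's formula in balls gives $g_k\to0$ in $L^1_{\rm loc}(\{t<0\})$.

For large $k$ we have $2s_k>s_*$, so
$$0\le\frac{w_k^{2s_k}-w_k}{\varepsilon_kw_k(0)}=g_k+g_k^{s_k}-\frac{w_k^{s_k}+w_k^{2s_k}}{w_k(0)}.$$
The last quotient is locally bounded below by a positive constant. This is a contradiction on $\{t<-s_*\}$.

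Hence $s_*=0$, and $w_t+e\cdot\nabla w\ge0$ for all $|e|<c$. The last assertion follows from the strong maximum principle. ∎

From now on fix $\sigma\in(\sigma_0,c)$, with $f'(0)<\sigma^2/4$ if $f'(0)<c^2/4$. Set $\mu=\sigma^2/2$.

**Lemma 7.** *Let $a<b$ be a platform with $f'(a)<c^2/4$. There are $\eta,C>0$ such that, for all $w\in\mathcal H$,*
$$w(t,x)\le a+\eta\quad\Longrightarrow\quad w(t-s,x)\le a+Ce^{-\mu s}\ \text{ for all }s\ge0.\tag{4.5}$$

*Proof.* By (4.2) it suffices to prove this for $v$ and $0\le s\le t$. Choose $\eta$ with $a+\eta<b'$ and $f(r)\le q(r-a)$ on $[a,a+\eta]$, where $q<\sigma^2/4$.

Suppose $v(t_0,x_0)\le a+\eta$. By (4.1), $v\le a+\eta$ in the cone $|x-x_0|\le\sigma(t_0-t)$. There $(v-a)^+$ is a subsolution of $\partial_t-\Delta-q$. The form of the datum shows that $v(0,x)=0$ for $|x-x_0|\le\sigma t_0-l$.

If $\Delta\omega$ is small, the function
$$\exp\tfrac\sigma2\big(\omega(x-x_0)-\sigma(t_0-t)+l\big)$$
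is a supersolution. It dominates $(v-a)^+$ on the parabolic boundary of the cone, hence inside. Evaluate at $x=x_0$. ∎

## 5. The direction of a front

From now on, $t_k\to\infty$, the sequence $x_k$ has direction $n$, and $d(x_k)/t_k\to c$.

**Proposition 8.** *Suppose $\log u(X_k)=o(t_k)$ and $u(X_k+\cdot)/u(X_k)\to h$ in $C^1_{\rm loc}$. If a unit vector $\nu$ satisfies $h_t(0)=-c\,\partial_\nu h(0)>0$, then $\nu=n$.*

*Proof.* Suppose $\nu\ne n$. For $c_+\in(c,2c)$ put
$$W=(-u_t-c_+\partial_\nu u)^+.$$
By hypothesis, $\int_{B_1(x_k)}W(t_k,\cdot)^2\ge e^{-o(t_k)}$. We show that this integral is exponentially small when $c_+$ is close to $c$.

Heat kernel bounds and interior estimates give $K>0$, independent of $c_+$, with
$$W\le e^{Kt/2-cd}\quad\text{for }t\ge2.\tag{5.1}$$
Let $g=\log(u+\iota)$, where $\iota=1$ if $f'(0)<c^2/4$ and $\iota=e^{-2Kt}$ otherwise. By Lemma 4, $|g_t|+|\nabla g|\le C_1$ and $W\le C(u+\iota)$. Call a point *good* if $W>0$, $d\ge\sigma_0t$ and $u\ge e^{-Kt}$ there.

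*Step 1: limits at good points.* Consider any sequence of good points with $t\to\infty$ and $c_+\downarrow c$. The corresponding limit $w\in\mathcal H$ has $w_t+c\,\partial_\nu w\le0$ at the origin. By Lemma 6 and the strong maximum principle, this quantity vanishes identically. So $w$ is a constant or a wave $\phi(x\cdot\nu-ct)$ with $\phi'<0$.

Suppose $w=0$ and $f'(0)\ge c^2/4$. The normalized translates then converge to a positive entire solution $\hat h$ of (3.1) with $\hat h(0)=1$. The Li–Yau inequality [LY] states that positive ancient solutions $y$ of the heat equation satisfy $\partial_t\log y\ge|\nabla\log y|^2$. At the origin it gives
$$f'(0)+|\nabla\hat h|^2\le\hat h_t\le-c\,\partial_\nu\hat h.$$
This forces $f'(0)=c^2/4$, $\nabla\hat h(0)=-c\nu/2$ and $\hat h_t(0)=c^2/2$.

In every case, therefore, $(g_t,\nabla g)\to(H,-H\nu/c)$ at the chosen points, with $0\le H\le C_1$. By Lemmas 5 and 6, $H=0$ implies $f'(w(0))<c^2/4$. The possible pairs $(w(0),H)$ form a compact set. So there are $M\ge1$ and $\delta>0$ such that all these limits satisfy
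$$f'(w(0))-MH\le c^2/4-\delta.\tag{5.2}$$

They also satisfy
$$\int f'(w(0,\cdot))\varphi^2\le\int|\nabla\varphi|^2+\frac{c^2}4\int\varphi^2\qquad(\varphi\in H^1(\mathbb R^N)).\tag{5.3}$$
For constants this holds because $f'(w)\le c^2/4$. For waves it holds because $-e^{cz/2}\phi'(z)$, with $z=x\cdot\nu$, is a positive solution of $\Delta y+(f'(\phi)-c^2/4)y=0$.

*Step 2: the weight.* Since $\nu\ne n$, there is $\gamma\in(0,1)$ such that, for large $k$, each $y\in U$ satisfies
$$(1-\gamma)|x_k-y|\ge d(x_k)\qquad\text{or}\qquad\frac{x_k-y}{|x_k-y|}\cdot\nu\le1-\gamma.$$
Define
$$\ell(y)=d(x_k)-\max\{e\cdot(x_k-y):\ |e|\le1,\ e\cdot\nu\le1-\gamma\}.$$
Then $|\nabla\ell|\le1$, $\nabla\ell\cdot\nu\le1-\gamma$, and $\ell\le0$ on $U$. Hence
$$\ell(x_k)=d(x_k),\qquad\ell(y)\le\min\{d(y),\ d(x_k)-(1-\gamma)|x_k-y|\}.\tag{5.4}$$

Set
$$\psi=\frac c2\ell-\kappa g,\qquad\kappa=\min\Big(\frac14,\frac{\gamma c^2}{2C_1}\Big),\qquad\vartheta=\frac{\kappa\gamma}{2M}.$$
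Along the sequences of Step 1, and uniformly in $k$,
$$\psi_t+|\nabla\psi|^2\le\frac{c^2}4-\kappa H(1-\nabla\ell\cdot\nu)+\frac{\kappa^2H^2}{c^2}+o(1)\le\frac{c^2}4-\vartheta MH+o(1).$$
Put $\varepsilon=\vartheta\delta/4$. By (5.2) we can fix $c_+$ close to $c$ and $T_0$ large, independently of $k$, so that at all good points with $t\ge T_0$,
$$\psi_t+|\nabla\psi|^2+\vartheta f'(u)\le(1+\vartheta)\frac{c^2}4-\vartheta\delta+\varepsilon.\tag{5.5}$$

Let $\varphi=We^\psi$, and let $\mathcal B(t)$ be the set of points that are not good at time $t$. We can also arrange that, for $t\ge T_0$,
$$\int f'(u)\varphi^2\le\int|\nabla\varphi|^2+\Big(\frac{c^2}4+\varepsilon\Big)\int\varphi^2+C\int_{\mathcal B(t)}\varphi^2.\tag{5.6}$$
To see this, take a partition $\sum\chi_r^2=1$ with supports of bounded diameter and $\sum|\nabla\chi_r|^2\le\varepsilon/2$. If the support of $\chi_r$ contains a good point, then $f'(u)$ is within $\varepsilon/2$ there of a translate of some $f'(w(0,\cdot))$ from Step 1, so (5.3) applies to $\chi_r\varphi$. All other pieces are supported in $\mathcal B(t)$. Sum over $r$, using
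$$\sum|\nabla(\chi_r\varphi)|^2=|\nabla\varphi|^2+\varphi^2\sum|\nabla\chi_r|^2.$$

*Step 3: the energy estimate.* Let $I(t)=\int\varphi^2$, which is finite by (5.4). Multiplying the equation of $-u_t-c_+\partial_\nu u$ by $We^{2\psi}$ gives
$$\tfrac12I'=-\int|\nabla\varphi|^2+\int\big(f'(u)+\psi_t+|\nabla\psi|^2\big)\varphi^2.$$
Using (5.5), and (5.6) multiplied by $1-\vartheta$, we get
$$I'\le(c^2-\vartheta\delta)I+C\int_{\mathcal B(t)}\varphi^2.$$

Everywhere $\varphi^2\le CW^{3/2}e^{c\ell}$. Where $d<\sigma_0t$, this is at most $Ce^{c\sigma_0t}$. Where $u<e^{-Kt}$, Lemma 4 gives $W\le Ce^{-Kt}$, so $\varphi^2\le C$ by (5.1) and (5.4). Likewise $\varphi^2\le C$ at $t=T_0$. The decay of $\ell$ in (5.4) now gives
$$\int_{\mathcal B(t)}\varphi^2\le Ct_k^Ne^{c\sigma_0t},\qquad I(T_0)\le Ct_k^N.$$
Therefore $I(t_k)\le Ct_k^Ne^{(c^2-\delta')t_k}$ for some $\delta'>0$, and
$$\int_{B_1(x_k)}W(t_k,\cdot)^2\le Ce^{-cd(x_k)}I(t_k)\le e^{-\delta't_k+o(t_k)}.$$
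This is the required contradiction. ∎

Call a sequence $X_k'$, defined along a subsequence of indices, *nearby* if $|X_k'-X_k|=o(t_k)$. Nearby sequences also have direction $n$.

By Lemma 3(a), $u\ge b/2$ along some nearby sequence. By Lemma 4, $\log(u+e^{-t})$ is Lipschitz. Hence $\log u(X_k')=o(t_k)$ along every nearby sequence, and Proposition 8 applies to all of them.

Let $\mathcal K\subset\mathcal H$ be the set of limits of $u(X_k'+\cdot)$ along nearby sequences. It is translation invariant and, by a diagonal argument, compact.

## 6. The pulled case

In this section we assume $c=c_m=2\sqrt{f'(0)}$, which we call the *pulled case*. Put $\lambda=c/2$ and $B_k(\delta)=\{X:|X-X_k|\le\delta t_k\}$.

**Lemma 9.** *As $w(X)\to0$, we have $(w_t,\nabla w)(X)/w(X)\to(c\lambda,-\lambda n)$, uniformly for $w\in\mathcal K\setminus\{0\}$. In particular, (4.5) holds on $\mathcal K$ with $a=0$.*

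*Proof.* Fix $c_+>c$ and let $F=u_t+c_+\partial_nu$.

*Step 1.* There are $\delta,\eta>0$ and $\lambda_1<\lambda$ such that, in $B_k(\delta)$ for large $k$,
$$u\le\eta\ \text{ and }\ F\ge0\quad\Longrightarrow\quad|\nabla\log u|\le\lambda_1.\tag{6.1}$$
Otherwise there is a nearby sequence along which $u\to0$, $F\ge0$ and $\nabla\log u\to-\lambda\nu$ with $|\nu|=1$. Here we use Lemma 4(b), which also shows that the normalized limit $h$ satisfies $|\nabla h|\le\lambda h$.

The nonnegative solution $\partial_\nu h+\lambda h$ of (3.1) vanishes at the origin. It follows that $h=e^{-\lambda(x\cdot\nu-ct)}$ for $t\le0$. Proposition 8 gives $\nu=n$. But then $F/u\to\lambda(c-c_+)<0$, a contradiction.

*Step 2.* Decrease $\delta$ so that $u\ge e^{-t}$, and hence $F\le Cu$, in $B_k(\delta)$. Choose $\gamma>0$ with $(1+\gamma)\lambda_1^2<\lambda^2$. Put $E=e^{-\lambda(\tilde d-ct)}$ and $r=|\nabla\log u|$. Direct computation gives, as $u\to0$,
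$$\frac{L(u^{1+\gamma})}{u^{1+\gamma}}=\gamma\big(\lambda^2-(1+\gamma)r^2\big)+o(1),$$
$$\frac{L\sqrt{uE}}{\sqrt{uE}}\ge\frac{(\lambda-r)^2}4-\frac\lambda2|\Delta\tilde d|+o(1).$$
Take $\eta$, $|\Delta\tilde d|$ and $\kappa>0$ small. Then
$$Z_1=Au^{1+\gamma},\qquad Z_2=\sqrt{uE}\,\exp\kappa\Big(\sqrt{1+|X-X_k|^2}-\frac{\delta t_k}2\Big)$$
satisfy $LZ_1\geq0$ and $LZ_2\ge0$ wherever $u\le\eta$ and $r\le\lambda_1$.

Choose $A$ so that $Z_1>F$ where $u\ge\eta$. By (6.1), $F-Z_1-Z_2$ is a subsolution of $L$ on the part of $B_k(\delta)$ where it is positive. Lemma 3(b) gives $u\le e^{o(t_k)}E$ on $B_k(\delta)$, so $Z_2>F$ on $\partial B_k(\delta)$ for large $k$. The maximum principle gives $F\le Z_1+Z_2$ in $B_k(\delta)$.

Along nearby sequences $Z_2\to0$. Therefore
$$w_t+c_+\partial_nw\le Aw^{1+\gamma}\quad\text{for all }w\in\mathcal K.$$

*Step 3.* Let $h$ be a limit of $w_k/w_k(0)$, where $w_k\in\mathcal K\setminus\{0\}$ and $w_k(0)\to0$. It is a positive entire solution of (3.1). Since $c_+>c$ was arbitrary, $h_t+c\,\partial_nh\le0$. Lemma 6 gives $h_t\ge c|\nabla h|$.

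Thus $h$ depends only on $z=x\cdot n-ct$, and $h''+2\lambda h'+\lambda^2h=0$. Positivity on $\mathbb R$ forces $h=e^{-\lambda z}$. The last assertion holds because $c\lambda>\mu$. ∎

**Lemma 10.** *The set $\mathcal K$ contains no constant in $(0,a_{m-1})$.*

*Proof.* Suppose $u(X_k'+\cdot)\to\beta\in(0,a_{m-1})$ along a nearby sequence. Choose $\alpha\in(0,\beta)$ with $f>0$ on $(0,\alpha]$. By continuity, $E_{c',b'}>0$ on $[\alpha,b')$ for some $c'>c$ and some $b'\in(\beta,a_{m-1})$ with $f(b')>0$. This gives a wave $\Phi$ of speed $c'$ descending from $b'$ to $\alpha$ on an interval $[0,l]$, with $\Phi'(0)=0$. Extend it by $b'$ to the left.

Fix $c_+\in(c,c')$ and $\zeta=(1,c_+n)$. By Lemma 9 and compactness, there are $\eta\in(0,\alpha)$ and a small $\delta>0$ such that $u_t+c_+\partial_nu<0$ on $B_k(\delta)\cap\{u=\eta\}$ for large $k$. So $u$ cannot descend to the level $\eta$ in the direction $-\zeta$.

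Put $S_k=\delta t_k/(2|\zeta|)$. Every limit of $u(X_k'-s_k\zeta+\cdot)$ with $0\le s_k\le S_k$ is therefore at least $\eta$. Being an entire solution, it is at least the first positive zero of $f$. Hence, for any fixed $R$ and large $k$, $u>\alpha$ in the tube of radius $R$ around the segment $\{X_k'-s\zeta:0\le s\le S_k\}$.

Since $x_k'$ has direction $n$, at the lower end of the segment we have $d\le ct_k-c_+S_k+o(t_k)$. Thus $\limsup d/t<c$ there, and Lemma 3(a) gives $u>b'$ on the base of the tube.

Let $y(t)$ be the centre of the tube at time $t$. Take $(N-1)/R_0\le c'-c_+$ and $R=R_0+l$. Then $\Phi(|x-y(t)|-R_0)$ is a subsolution in the tube, and it lies below $u$ on the parabolic boundary. So $u(X_k')\ge b'>\beta$, a contradiction. ∎

## 7. Proofs of the theorems

### Proof of Theorem 1

Pass to a subsequence along which $d(x_k)/t_k$ converges in $[0,\infty]$. If the limit is not one of $c_1,\dots,c_m$, Lemma 3 shows that the translates tend to a platform. Otherwise call the limit $c$. We must then classify the elements of $\mathcal K$.

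Let $J$ be the largest index with $c_J=c$. By Lemma 3, elements of $\mathcal K$ take values in $[a_J,b]$. Each platform in $[a_J,b)$ is an $a_j$ with $c_j=c$. For each of them, (4.5) holds on $\mathcal K$, by Lemma 7 or Lemma 9.

By Lemma 6, each $w\in\mathcal K$ tends to $\inf w$ as $t\to-\infty$ and to $\sup w$ as $t\to+\infty$, locally uniformly. Both constants belong to $\mathcal K$. For nonconstant $w$ put $p_w=-\nabla w/w_t$, so that $|p_w|\le1/c$.

**Step 1.** *If $w\in\mathcal K$ is nonconstant, $\inf w=a_j$, and $p_w$ is constant, then $w=\phi_j(x\cdot n-ct+z)$.*

First suppose $f'(a_j)<c^2/4$. If $p_w=0$, then $w_t=f(w)$, which contradicts (4.5) because $f'(a_j)<\mu$. So $w$ is a planar wave of speed $c'=1/|p_w|\ge c$.

If this wave were not steep, its exponential rate of decay as $t\to-\infty$ would be
$$c'\lambda_-=\lambda_-^2+f'(a_j)\le2f'(a_j)<\mu,$$
again contradicting (4.5). So it is steep. Its phase curve must vanish at $\sup w$, so (F3) excludes $c'>c$. By (F1) its profile is $\phi_j$, and by Proposition 8 its direction is $n$.

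The remaining possibility is the pulled case with $a_j=0$. Lemma 9 gives $p_w=n/c$. Lemma 10 gives $\sup w\ge a_{m-1}$, and (F3) excludes strict inequality. Uniqueness of $E_{c,a_{m-1}}$ identifies the profile as $\phi_m$.

**Step 2.** By (4.5), constants in $\mathcal K$ cannot accumulate at a platform from above. So if $\mathcal K$ contains constants that are not platforms, there is a smallest one; call it $\beta$. Otherwise put $\beta=b$. Let $\mathcal K_\beta=\{w\in\mathcal K:w\le\beta\}$. The infimum of every nonconstant $w\in\mathcal K_\beta$ is a platform.

*We claim that $p_w\equiv n/c$ for every nonconstant $w\in\mathcal K_\beta$.*

Let $M$ be the supremum of $|p_w-n/c|$ over all such $w$ and all points, and suppose $M>0$.

This supremum is not attained. If it were attained by $w$ at $X$, put $e=(p_w(X)-n/c)/M$. Then $w_t\,(M-e\cdot(p_w-n/c))$ would be a nonnegative solution of the linearized equation vanishing at $X$, hence identically. This would make $p_w$ constant, contradicting Step 1.

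Choose $q\in(0,\sigma^2/4)$, with $q>f'(0)$ if $f'(0)<c^2/4$. In the pulled case, use Lemma 9 to choose $\eta>0$ with $|p_w-n/c|<M/2$ wherever $w<\eta$. Otherwise let $\eta=0$. By Lemma 5, the compact set
$$\{w\in\mathcal K_\beta:\ f'(w(0))\ge q,\ w(0)\ge\eta\}$$
contains no constants. So there is $M'\in(M/2,M)$ with $|p_w(0)-n/c|\le M'$ on this set.

Fix a nonconstant $w\in\mathcal K_\beta$ and put
$$V=\big(|\nabla w+nw_t/c|-M'w_t\big)^+.$$
It is a supremum of solutions of the linearized equation, and $f'(w)<q$ where $V>0$. Hence $V_t\le\Delta V+qV$ weakly.

Lemma 6 gives $w(-s,y)\le w(-s+|y|/c,0)$. Together with (4.5) and interior estimates for $w-\inf w$, this yields
$$V(-s,y)\le C_we^{-\mu(s-|y|/c)}\qquad(s\ge0,\ y\in\mathbb R^N).$$
Integrating against the heat kernel, we get, for $s\ge1$,
$$V(0)\le Cs^{N/2}e^{(q-\mu+\mu^2/c^2)s}.$$
Since $\mu-\mu^2/c^2\ge\sigma^2/4>q$, letting $s\to\infty$ gives $V(0)=0$. By translation invariance $M\le M'$, a contradiction.

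This proves the claim. By Step 1, all nonconstant elements of $\mathcal K_\beta$ are terrace waves with direction $n$.

**Step 3.** *The constant $\beta$ is a platform.*

Suppose $a_j<\alpha<\beta<a_{j-1}$, and $u(X_k'+\cdot)\to\beta$ along a nearby sequence. Let $s_k$ be the last time before $t_k'$ at which $u(s_k,x_k')=\alpha$. Then $t_k'-s_k\to\infty$, and $t_k'-s_k=o(t_k)$ by Lemma 3(b). So a limit $w$ of $u(s_k+\cdot,x_k'+\cdot)$ belongs to $\mathcal K$, and $w(0)=\alpha$.

For fixed $t$, (4.1) and (4.2) give
$$u(s_k+t,x_k')\le v(t_k'-T,x_k')+o(1)\le u(X_k')+o(1).$$
Thus $w(t,0)\le\beta$ for all $t$, and $w\le\beta$ by Lemma 6. By minimality of $\beta$, $w$ is not constant. Step 2 then shows that its profile is $\phi_j$, whose supremum $a_{j-1}$ exceeds $\beta$. This is a contradiction.

Hence all constants in $\mathcal K$ are platforms, and $\mathcal K_\beta=\mathcal K$. Theorem 1 follows. ∎

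### Proof of Theorem 2

Let $t_k\to\infty$. If $d(x_k)$ stays bounded, then $u(t_k,x_k+\cdot)\to1$. Otherwise pass to a subsequence with $d_k=d(x_k)\to\infty$ and $(x_k-\xi_k)/d_k\to n\in\mathcal E$, where $\xi_k\in\pi_{x_k}$.

By (1.3), there are $\varepsilon_k\to0$ such that every $y\in U$ satisfies
$$|x_k-y|^2\ge d_k^2+|y-\xi_k|^2-2\varepsilon_kd_k|y-\xi_k|.$$
So $y_k\in U$ and $|x_k-y_k|/d_k\to1$ imply $|y_k-\xi_k|=o(d_k)$. Thus $x_k$ has direction $n$, and Theorem 1 gives the inclusion "$\subset$".

Conversely, let $e\in\mathcal E$ be defined by a sequence $x_k$, and fix $j$ and $z$. Since $u(\cdot,x_k)$ goes from $0$ to $1$, there is $t_k$ with $u(t_k,x_k)=\phi_j(z)$. By Lemma 3(b), $t_k\to\infty$. Theorem 1 gives $u(t_k,x_k+x)\to\phi_j(x\cdot e+z)$. Since $\Omega(u)$ is closed, letting $z\to\pm\infty$ shows that it contains all the platforms. ∎
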